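# Decay for the wave, Maxwell and Teukolsky equations on Kerr, up to and including extremality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove pointwise decay for general solutions of the Teukolsky equation of spin $s\in\{0,\pm1,\pm2\}$ on the Kerr exterior, uniformly in the closed range $|a|\le M$. There is no symmetry assumption and no restriction on the azimuthal number. Up to logarithms, solutions are $O(\tau^{-1})$ at fixed radius outside the horizon and $O(\tau^{-1/2-s})$ on it. The horizon exponent is optimal when $|a|=M$. In particular, scalar waves on extremal Kerr are bounded and decay. For Maxwell fields we prove a conjecture of Benomio and Teixeira da Costa, with a faster energy decay rate and without its restriction to one azimuthal mode.

## 1. Introduction

### 1.1 Previous results

For $|a|<M$, boundedness and decay are due to Dafermos, Rodnianski and Shlapentokh-Rothman [DRS] for scalar waves, and to Shlapentokh-Rothman and Teixeira da Costa [ST] for the Teukolsky equation. Benomio and Teixeira da Costa [BT] treat the full Maxwell system. Hintz [H1] and Szeftel [Sz] have recently given proofs of nonlinear stability. None of these results is uniform as $|a|\to M$.

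Much less is known at extremality.

- Aretakis proved decay and a horizon instability for axisymmetric scalar waves [A1, A2].
- Teixeira da Costa proved mode stability [T].
- Casals, Gralla and Zimmerman predicted the rates for a fixed azimuthal mode [CGZ, GZ]. For $s=0$, Gajic proved azimuthal instabilities, and obtained fixed-mode asymptotics under an a priori integrability assumption [G1].
- Decay without symmetry is known in two related problems: slowly rotating extremal Kerr–Newman, by Fang, Giorgi and Wan [FGW], and charged fields on near-extremal and extremal Reissner–Nordström, by Gajic [G2].

Even the boundedness of general scalar waves on extremal Kerr has remained open; see [H2] and [G2]. For Maxwell fields, [BT, Conjecture 5.6] proposes estimates for one azimuthal mode, uniform in $|a|\le M$. That paper calls the sum over all modes a major open problem already for scalar waves.

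### 1.2 Results

By scaling and reflection take $M=1$ and $0\le a\le1$. Put
$$d=\sqrt{1-a^2},\quad r_+=1+d,\quad \Delta=r^2-2r+a^2,\quad \Omega=\frac a{2r_+},\quad \sigma=|s|,\quad \beta=\max(s,0).$$
Let $\phi$ be $\Delta^s$ times Teukolsky's variable. In ingoing coordinates $(v,r,\theta,\varphi)$ his equation is
$$\mathcal P\phi:=\Delta\partial_r^2\phi+2\big[(1-s)(r-1)+(r^2+a^2)\partial_v+a\partial_\varphi\big]\partial_r\phi+2(1-2s)r\partial_v\phi-(\mathcal Q+s-s^2)\phi=0,\tag{1.1}$$
where
$$\mathcal Q=L_s-a^2\sin^2\theta\,\partial_v^2-2a\partial_v\partial_\varphi+2ias\cos\theta\,\partial_v .$$
Here $L_s$ is the spin-weighted spherical Laplacian, with eigenvalues $\ell(\ell+1)$ for $\ell\ge\sigma$. For $s=0$, (1.1) is the wave equation.

We use the hyperboloidal coordinates of [PM]:
$$\tau=v-\eta(r),\quad \eta=2r+4\log r,\quad z=1/r\in[0,z_+],\quad z_+=1/r_+,\quad \zeta=z_+-z .$$
Set $\Psi=r\phi$, $T=\partial_\tau$, $Z=\partial_\varphi$ and $T_H=T+\Omega Z$. Let $\Gamma$ denote either $T$ or the covariant derivative on the unit sphere.

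The wave operator $\mathcal L=r\mathcal Pr^{-1}$ has coefficients smooth in $a$ and smooth up to the horizon $\zeta=0$ and null infinity $z=0$. The slices of constant $\tau$ are spacelike, and both boundaries are outflow null hypersurfaces. So on bounded time intervals, solutions satisfy Sobolev estimates uniform in $a$ and depend continuously on $a$.

A *solution* means a solution of $\mathcal L\Psi=0$ with smooth data on $\{\tau=0\}\times[0,z_+]\times S^2$. The data need not vanish at either boundary. Write
$$\mathbb D_N=\big\|(\Psi,T\Psi)|_{\tau=0}\big\|_{H^N([0,z_+]\times S^2)},\qquad \lambda(\tau)=\mathbb D_N\,\tau^{-1}(\log\tau)^N .$$

**Theorem 1.** Let $s\in\{0,\pm1,\pm2\}$, $n\in\mathbb N$ and $R\ge4$. There are $N$ and $C$, independent of $a\in[0,1]$, such that every solution satisfies, for $\tau\ge3$ and $i+j+l+|\alpha|\le n$,
$$|d^{\,l}\,T_H^j\partial_z^i\Gamma^\alpha\Psi|\le C\lambda(\tau)\,(\zeta+\tau^{-1})^{\min(s-\frac12-i+j+l,\ \beta)}\qquad(r\le R),\tag{1.2}$$
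$$|T^j\partial_z^i\Gamma^\alpha\Psi|\le C\lambda(\tau)\,(z+\tau^{-1})^{\min(-s-\frac12-i+j,\ 0)}\qquad(r\ge R).\tag{1.3}$$

In the next two statements, $N$ and $C$ are again independent of $a$.

**Corollary 2.** Scalar waves satisfy $|r\phi|\le C\,\mathbb D_N\tau^{-1/2}(\log\tau)^N$ on the whole exterior, horizon included. Their degenerate energy satisfies
$$\int\big(z^4\Delta|\partial_z\Psi|^2+|\Gamma\Psi|^2+|\Psi|^2\big)\,dz\,dS^2\le C\lambda(\tau)^2 .$$

For a Maxwell field, let $\alpha,\underline\alpha$ be the extreme components and $\upsilon=(\widehat\rho,\widehat\sigma)$ the modified middle components of [BT, §3]. The Coulomb solutions are those with $\alpha=\underline\alpha=0$ and $\upsilon$ constant.

**Theorem 3.** Consider a smooth Maxwell field whose spin $\pm1$ variables are solutions in the above sense, and let $\mathbb D_N$ be the sum of their data norms. Let $\upsilon_0$ be the value of $\upsilon$ for the Coulomb solution with the same charges. For $r\le R$,
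$$|\alpha|\le C\lambda\,(\zeta+\tau^{-1})^{\frac12},\qquad|\upsilon-\upsilon_0|\le C\lambda\,(\zeta+\tau^{-1})^{-\frac12},\qquad|\underline\alpha|\le C\lambda\,(\zeta+\tau^{-1})^{-\frac32}.$$
Moreover, Conjecture 5.6 of [BT] holds with data quantities $\mathbb D_N^2$ and without restriction on the azimuthal number. Its degenerate energies are $O(\lambda^2)$, where the conjectured rate was $\tau^{-1+\epsilon}$.

**Theorem 4.** Let $a=1$. For each $s$ there is a solution such that, for every $\epsilon>0$,
$$\limsup_{\tau\to\infty}\ \tau^{\frac12+s+\epsilon}\|\Psi(\tau,z_+)\|_{L^2(S^2)}=\infty .$$

Thus for $s=-1,-2$ the field itself can be unbounded along the extremal horizon.

Our estimates lose finitely many derivatives, and we do not prove energy boundedness without loss. We also do not treat the gauge-dependent part of linearised gravity.

### 1.3 Method and quoted results

The core is a real-frequency resolvent estimate, Proposition 5. It loses only powers of the frequencies and logarithms of the distance to the thresholds $\omega=0$ and $\omega=m\Omega$.

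Allowing such losses makes a fine analysis of trapping unnecessary. In a suitable variable the leading potential has a single hump, so a solution is controlled by its amplitudes at the two ends. A conserved flux bounds these amplitudes, except at superradiant frequencies. There we prove a quantitative version of Whiting's argument that is polynomial in all frequencies and uniform as $d\to0$.

Following a strategy proposed in [G1] and used in [G2], we work with $a<1$ and pass to the limit at the end. For Theorem 1 we quote two results on Kerr. One is the Teukolsky–Starobinsky identities, stated in §2.3. The other is the following weak consequence of [DRS] and [ST, Theorem A of the second paper], whose weighted initial energies are bounded by $C\,\mathbb D_J^2$ for large $J$.

> **(SB)** For each fixed $a<1$ there is $J$ such that $\sup_{\tau\ge0,\,r\le R}|\Psi|\le C_{a,R}\,\mathbb D_J$ for every $R<\infty$.

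We use (SB) only to justify a Fourier representation. Its constant does not enter our estimates.

## 2. The radial equation

### 2.1 The main estimate

Assume $a<1$. On functions proportional to $e^{-i\omega\tau+im\varphi}$ with $\omega$ real,
$$\mathcal Q=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\Big(\frac{m+s\cos\theta}{\sin\theta}-a\omega\sin\theta\Big)^2+s^2+4a\omega s\cos\theta.\tag{2.1}$$
This operator is self-adjoint. Its eigenvalues $Q=Q_\ell$, $\ell\ge\max(|m|,\sigma)$, are continuous in $a\omega$ and are the same for $\pm s$. Since $\mathcal Q-L_s$ is a bounded multiplication operator,
$$|Q-\ell(\ell+1)|\le|\omega|(|\omega|+4+2|m|).\tag{2.2}$$

Put $x=r-1$, $\rho=r-r_+$ and
$$K=\omega(r^2+a^2)-am=k+\omega\Delta+2\omega\rho,\qquad k=2r_+(\omega-m\Omega).$$
The radial profiles are related by $\phi=ze^{i\omega\eta}\Psi$. Substitution in (1.1) gives
$$\begin{aligned}\mathcal L&=z^2D\,\partial_z^2+b\,\partial_z+c-Q,\\ D&=z^2\Delta=\zeta(2d+a^2\zeta),\\ b&=4zD-2(1-s)z(1-z)+2i\big(z^2K-\omega(2+4z)D\big).\end{aligned}\tag{2.3}$$
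Here $c$ is a polynomial in $z,a,\omega,m$, and $c|_{z=0}=s(s+1)+16\omega^2-4am\omega-4is\omega$.

Assume $\omega k\ne0$. Define
$$h=\min(1,|k|+d),\quad h_0=\min(1,|\omega|),\quad h_*=\min(h,h_0),\quad P=2+|\omega|+\ell+\log(1/h_*),$$
and
$$w_\gamma=(\zeta+h)^{\frac12-s}(z+h_0)^{\frac12+s-\gamma},\qquad \varkappa=(\zeta+h)(z+h_0),\qquad \|\Psi\|_{n,\gamma}=\sum_{i\le n}\sup_z w_\gamma\varkappa^i|\partial_z^i\Psi| .$$

**Proposition 5.** For each $n$ there is $N$, independent of $a,\omega,m,\ell$, with the following property. For $f\in C^\infty[0,z_+]$, the equation $\mathcal L\Psi=f$ has a unique solution in $C^\infty[0,z_+]$, and
$$\|\Psi\|_{n,\gamma}\le P^N\|f\|_{N,\gamma}\qquad(\gamma=0,\dots,\beta).$$

**Convention for §§2–5.** We write $A\lesssim B$ for $A\le P^CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. Constants $C$, and those implicit in $O(\cdot)$, are independent of $a,\omega,m,\ell$. In particular $e^{O(\log P)}\lesssim1$. Large exponents $N_0,N_1,N_2,N_3$ will be fixed in that order.

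Complex conjugation and $\theta\mapsto\pi-\theta$ reverse the signs of $\omega$ and $m$. So we assume $\omega>0$ in the proof. The superradiant frequencies are then those with $k<0$.

### 2.2 Schrödinger form

Define $y>0$ by $x=d\cosh y$, so that $\partial_y=\sqrt\Delta\,\partial_r$. Set
$$W=\frac K{\sqrt\Delta},\qquad q=W^2-Q-\frac14,\qquad \Theta=\int_4^r\frac K\Delta\,dr,\qquad u=\Delta^{\frac14-\frac s2}e^{-i\Theta}\phi .$$
Let $\mathfrak f$ be obtained from $f$ by the same factor that turns $\Psi$ into $u$. With $'=\partial_y$, the equation becomes
$$u''+\Big(q+2isW'+\frac{1/4-s^2}{\sinh^2y}\Big)u=\mathfrak f.\tag{2.4}$$
Conjugation exchanges the homogeneous equations of spins $s$ and $-s$. We also have
$$W'=2\omega r-W\coth y=\frac x\Delta\Big(\omega\Delta+\frac{2\omega d\rho}x-k\Big).\tag{2.5}$$

The last bracket increases from $-k$ to $\infty$. If $k<0$, then $W$ increases from $-\infty$ to $\infty$. If $k>0$, then $W>0$ and $W'$ changes sign once. In both cases,
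$$|W|\text{ first decreases and then increases.}\tag{2.6}$$

### 2.3 The conserved flux

We use the Teukolsky–Starobinsky identities [TP] in the following form. The operators
$$\mathcal S_{\pm\sigma}=\Delta^{\frac\sigma2+\frac14}(\partial_r\pm iK/\Delta)^{2\sigma}\Delta^{\frac\sigma2-\frac14}$$
map homogeneous solutions of (2.4) of spin $\pm\sigma$ to those of spin $\mp\sigma$. On solutions, $\mathcal S_{-s}\mathcal S_s=\mathcal C_\sigma$, where $\mathcal C_0=1$ and
$$\begin{aligned}\mathcal C_1&=Q^2+4am\omega-4a^2\omega^2,\\ \mathcal C_2&=\mathcal C_1\big[(Q-2)^2+36am\omega-36a^2\omega^2\big]+(2Q-1)(96a^2\omega^2-48am\omega)+144\omega^2(1-a^2).\end{aligned}$$
The constant $\mathcal C=\mathcal C_\sigma$ is strictly positive for all real $\omega$ and $0\le a\le1$ [CT]. At $\omega=0$ this is visible from the formulas.

Call the frequency *tame* if $|K(r)|\le r(1+\sqrt{Q_+})$ for some $r\ge r_+$, where $Q_+=\max(Q,0)$. If it is not tame, then $k>1$ and $q>0$ everywhere.

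**Lemma 6.** At tame frequencies, $Q\ge-C$ and $\mathcal C\ge1/C$.

*Proof.* By (2.1), $Q\ge-8\omega$, and there is a $\theta$ with $|m-a\omega\sin^2\theta|\le2+\sqrt{Q+8\omega}$. Since
$$K=\omega(r^2+a^2\cos^2\theta)-a(m-a\omega\sin^2\theta),$$
tameness gives $\omega\le3+2\sqrt{Q_+}+\sqrt{8\omega}$. Hence $\omega+|m|\le C(1+\sqrt{Q_+})$, and so $Q\ge-C$.

For large $Q$ it follows that $\mathcal C=Q^{2\sigma}(1+O(Q^{-1}))$. For bounded $Q$, (2.2) confines $(a,\omega,m,\ell)$ to a compact set, on which $\mathcal C$ is continuous and positive. ∎

Let $u^H_s$ be the homogeneous solution with $\phi$ smooth at $r_+$ and $\phi(r_+)=1$. Let
$$u_s^\infty=r^{-\frac12-s}e^{i\Theta}(1+o(1))$$
be the one with $\Psi$ smooth at $z=0$. These classical solutions are constructed in Lemma 7.

Applying $\mathcal S$ to their expansions, with $e^{-2i\Theta}\sim\mathrm{const}\cdot\rho^{-ik/d}$ at the horizon, gives
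$$\mathcal S_\sigma u^\infty_\sigma=(2i\omega)^{2\sigma}u^\infty_{-\sigma},\qquad \mathcal S_{-\sigma}u^H_{-\sigma}=\Pi\,u^H_\sigma,\qquad \Pi=\prod_{j=1-\sigma}^{\sigma}(2jd-2ik).\tag{2.7}$$
The reverse maps therefore have factors $\mathcal C/(2i\omega)^{2\sigma}$ and $\mathcal C/\Pi$.

Write $\operatorname{Wr}(u_1,u_2)=u_1u_2'-u_1'u_2$. For a homogeneous solution $u$, both $\bar u$ and $\mathcal S_su$ have spin $-s$. So
$$F(u)=\frac{(-1)^\sigma}{2i}\operatorname{Wr}(\bar u,\mathcal S_su)$$
is constant. Evaluation at the ends gives $\operatorname{Wr}(\overline{u_s^\infty},u^\infty_{-s})=2i\omega$ and $\operatorname{Wr}(\overline{u^H_s},u^H_{-s})=2sd-2ik$. Therefore
$$F(u_s^\infty)=\begin{cases}\omega(2\omega)^{2\sigma},&s\ge0,\\ \mathcal C\,\omega(2\omega)^{-2\sigma},&s<0,\end{cases}\qquad F(u_s^H)=\begin{cases}-k\prod_{j=1}^\sigma4(k^2+j^2d^2),&s\le0,\\[2pt] -\dfrac{\mathcal C}{4k\prod_{j=1}^{\sigma-1}4(k^2+j^2d^2)},&s>0.\end{cases}\tag{2.8}$$

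## 3. The two ends

Use the coordinate $t=\zeta/h$ at the horizon and $t=z/h_0$ at infinity. Put $X=h/|k|$ if $s>0$, and $X=1$ otherwise. Note that $X\gtrsim1$.

**Lemma 7.** There is $t_*=P^{-C}$ such that the following hold on $0\le t\le t_*$, at either end.

1. For smooth $f$ there is a smooth solution of $\mathcal L\Psi=f$ with $\|\Psi\|_{C^n_t}\lesssim\|f\|_{C_t^{N(n)}}$ for each $n$.
2. The smooth homogeneous solutions form a line. Let $\Psi_e$ be the one corresponding to $u^H_s/X$, respectively $u^\infty_s$. Then $\|\Psi_e\|_{C^n_t}\lesssim1$, and $|\Psi_e|+|\partial_t\Psi_e|\gtrsim1$ wherever $t\gtrsim1$.
3. At the horizon with $s>0$, the Taylor coefficients of $\Psi_e$ of order less than $s$ are $\lesssim|k|/h$. The largest of those of order at most $s$ is $\approx1$.

*Proof.* By (2.3), the equation has the form $p\Psi_{tt}+\tilde b\Psi_t+\tilde c\Psi=f$, with coefficients $\lesssim1$ in every $C^n_t$. Put $\delta=d/h$ at the horizon and $\delta=0$ at infinity. For $t\le t_*$ and $t_*$ small,
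$$C^{-1}t(t+\delta)\le p\le Ct(t+\delta),\qquad|p_t|+|\operatorname{Re}\tilde b|\le C(t+\delta),\qquad\delta+|\operatorname{Im}\tilde b|\ge C^{-1}.$$

*Formal solutions.* The recursion for the Taylor coefficient $\Psi_n$ divides by $n\big((n-1)p_t(0)+\tilde b(0)\big)$. This equals
$$2nz_+^2\,\frac{(n-s)d-ik}h\ \text{ at the horizon},\qquad-\frac{2in\omega}{h_0}\ \text{ at infinity}.$$
It never vanishes. Its modulus is at least $1/C$, except for $n=s>0$ at the horizon, where it is $\approx1/X$.

In that exceptional case, the series of $u_s^H$ has $|\Psi_n|\lesssim1$ for $n<s$ and $|\Psi_n|\lesssim X$ for $n\ge s$. We claim that $\max_{n\le s}|\Psi_n|\gtrsim X$. If $|k|\ge1$ this is clear. Otherwise the frequency is tame, and (2.7) gives
$$h^{2s}|\partial_r^{2s}\phi(r_+)|=h^{2s}\mathcal C/|\Pi|\gtrsim X .$$
The recursion bounds the left side by $P^C\max_{n\le s}|\Psi_n|$. This proves the claim and part 3.

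For the inhomogeneous equation, start from $\Psi_0=0$. In the exceptional case, if the above maximum is attained at $n=s$, subtract the multiple of the homogeneous series that cancels $\Psi_s$. If it is attained at some $n<s$, then $X\lesssim1$ and no subtraction is needed. In all cases we obtain a formal solution with $|\Psi_n|\lesssim\|f\|_{C_t^{n+2}}$.

*Actual solutions.* Set $v_1=p\Psi_t$ and $v_2=v_1+(\tilde b-p_t)\Psi$. Then
$$\partial_tv_1=-\frac{\tilde b-p_t}p\,v_1-\tilde c\,\Psi+f,\qquad\partial_tv_2=(\tilde b_t-p_{tt}-\tilde c)\Psi+f .$$
The quantity $\mathcal N=|v_1|+|v_2|+\delta|\Psi|$ satisfies $|\Psi|\le C\mathcal N$. Only the real part of $\tilde b$ affects $|v_1|$. So, after decreasing $t_*$,
$$|\partial_t\mathcal N|\le C_1\mathcal N/t+2|f|\tag{3.1}$$
with an absolute constant $C_1$.

Truncate a formal solution so that its error is of order $t^N$, with $N>C_1$. By (3.1), Duhamel's integral from $t=0$ converges. It gives a correction with $\mathcal N$ of order $t^{N+1}$, with a constant polynomial in $P$. Also by (3.1), a homogeneous solution with $\mathcal N=o(t^{C_1})$ vanishes. So the result does not depend on $N$, and a smooth solution is determined by its Taylor series.

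By the equation, each derivative of the correction costs at most $P^Ct^{-2}$. Taking $N$ large gives smoothness and the upper bounds.

Finally, $\Psi_e$ has a Taylor coefficient $\gtrsim1$ of order at most two. By Taylor's theorem, $|\Psi_e|\gtrsim1$ at some point $t\gtrsim1$. The lower bound in part 2 now follows from (3.1). ∎

Put $t_0=P^{-N_0}\le t_*/2$. Call the frequency *near threshold* if $|k|\le P^{-N_1}h$.

**Lemma 8.** If $N_0$ and then $N_1$ are large, then near threshold $(|u_s^H|/\sqrt y)'>0$ at the point $\zeta=ht_0$.

*Proof.* Here $h/2\le d\le h$. So $y^2/t$ lies between two positive constants, and $t\partial_t\log\Delta=1+O(t)$. Up to a constant factor,
$$|u^H_s|/\sqrt y=(\sinh y/y)^{1/2}\,\Delta^{-s/2}|\phi|,\qquad\text{and}\qquad t\partial_t\log(\sinh y/y)\ge t/C .$$
If $s\ne0$, Lemma 7 makes $t\partial_t\log|\phi|$ at $t_0$ as close to $\beta$ as we like. This suffices, since $\beta-s/2=\sigma/2>0$.

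If $s=0$, then $Q\ge0$ by (2.1), and (1.1) gives $\partial_r\phi(r_+)=(Q+2i\omega r_+)/(2d-2ik)$. Hence
$$t\partial_t\log|\phi|\ge-P^C(t|k|/h+t^2).$$
At $t=t_0$ this is dominated by the positive term $t/C$. ∎

## 4. The middle interval

Let $I=[y_-,y_+]$ be the interval on which $\zeta\ge ht_0$ and $z\ge h_0t_0$. Then $1\le|I|\lesssim1$ and $y_-\gtrsim1$, so $y_+/y_-\lesssim1$.

On $I$ we have $\coth y\lesssim1$, $\omega r\lesssim1$ and
$$|W|\le|k|/\rho+\omega(\rho+4)\lesssim1.\tag{4.1}$$
By (2.5), every $y$-derivative of $W$ is also $\lesssim1$. Furthermore $|u|\approx w_0|\Psi|$ and $|dz/dy|\approx\varkappa$ on $I$.

Write $U=(u,u')$, $\|u\|=\sup_I|U|$ and $\|\mathfrak f\|_\infty=\sup_I|\mathfrak f|$. By (2.6), $I$ is a union of consecutive intervals $I_-,I_0,I_+$, some of which may be absent, such that:

- on $I_-$, $q\ge0$ and $|W|$ decreases;
- on $I_0$, $q\le0$;
- on $I_+$, $q\ge0$ and $|W|$ increases.

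**Lemma 9.** Every solution of (2.4) on $I$ satisfies
$$\|u\|\lesssim|U(y_-)|+|U(y_+)|+\|\mathfrak f\|_\infty .$$
If $q\ge0$ on $I$, either endpoint term may be dropped. If $I_-$ is absent and $(|u|/\sqrt y)'(y_-)\ge0$, the term at $y_-$ may be dropped.

*Proof.* On $I_\pm$ we use an energy of Sonin type:
$$E=|u'|^2+(q+\mu^2)|u|^2\approx|U|^2,\qquad\mu=\frac1{\sinh y}+\frac1{|I|}.$$
By (2.4),
$$\big|E'-q'|u|^2\big|\le C\Big(\frac{|\mu'|}\mu+\mu+\frac{|W'|}{\sqrt{q+\mu^2}}\Big)E+2|\mathfrak f|\sqrt E.\tag{4.2}$$
The first two coefficients have integral $O(\log P)$. So does the third. Indeed, on each of $I_\pm$ the function $\xi=|W|-\sqrt{(Q+1/4)_+}$ is monotone and nonnegative, and $q\ge\xi^2$. The integral is therefore at most
$$\int_0^{P^C}(\xi^2+|I|^{-2})^{-1/2}d\xi=O(\log P).$$

Integrate (4.2) rightwards on $I_-$ and leftwards on $I_+$. In both cases the term $q'|u|^2$ has the favourable sign. Gronwall's inequality gives
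$$\sup_{I_\pm}|U|\lesssim|U(y_\pm)|+\|\mathfrak f\|_\infty .$$
If $q\ge0$ on all of $I$, then also $\int_I|q'|/(q+|I|^{-2})=O(\log P)$. In that case we may integrate across $I$ in either direction.

On $I_0$, the imaginary part of the potential drops out of Kato's inequality. We get $|u|''\ge-|u|/(4y^2)-|\mathfrak f|$, that is,
$$\big(y\,(|u|/\sqrt y)'\big)'\ge-\sqrt y\,|\mathfrak f|$$
in the sense of distributions. The maximum principle bounds $|u|$ on $I_0$ by its endpoint values and $\|\mathfrak f\|_\infty$, up to a factor $P^C$. If $(|u|/\sqrt y)'\ge0$ at the left endpoint, two integrations give the bound using the right endpoint alone.

Finally, the equation and interpolation on unit intervals bound $u'$. ∎

Normalise
$$u_H=h^{s-\frac12}X^{-1}u_s^H,\qquad u_\infty=h_0^{-s-\frac12}u_s^\infty .$$
Lemma 7 gives $|U_H(y_-)|\approx|U_\infty(y_+)|\approx1$. Call $u$ *admissible* if
$$U(y_-)=c_-U_H(y_-),\qquad U(y_+)=c_+U_\infty(y_+)$$
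for some $c_\pm\in\mathbb C$. Our goal is to show that admissible solutions satisfy
$$\sup_I\,(z+h_0)^{-\gamma}|U|\lesssim\sup_I\,(z+h_0)^{-\gamma}|\mathfrak f|\qquad(\gamma=0,\dots,\beta).\tag{4.3}$$

**Lemma 10.** For admissible $u$, at every frequency,
$$\|u\|\lesssim\min(|c_-|,|c_+|)+\|\mathfrak f\|_\infty.\tag{4.4}$$
If $k>0$, or if the frequency is near threshold, then $\|u\|\lesssim\|\mathfrak f\|_\infty$.

*Proof.* The operator $\mathcal S_s$ is a product of $2\sigma$ factors $\partial_y\pm iW+\mathrm{const}\cdot\coth y$. Eliminating higher derivatives with the homogeneous equation expresses $F$, at each point of $I$, as a sesquilinear form in $U$ with coefficients $\lesssim1$. This form is conserved by the homogeneous flow. Along a solution of (2.4) its derivative is therefore $\lesssim|\mathfrak f||U|$, and
$$\big||c_+|^2F(u_\infty)-|c_-|^2F(u_H)\big|\lesssim\|\mathfrak f\|_\infty\|u\|.\tag{4.5}$$

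By (2.8), $F(u_\infty)>0$ and $F(u_H)$ has the sign of $-k$. At tame frequencies, Lemma 6 gives
$$F(u_\infty)\approx1,\qquad|F(u_H)|\approx|k|/h.\tag{4.6}$$

*Near threshold.* The frequency is tame. We check that $I_-$ is absent when $N_1$ is large. If $\omega\le P^{-10}$, then (2.2) and (4.1) give $Q\ge-1/8$ and $|W(y_-)|\le1/4$, so $q(y_-)<0$. If $\omega>P^{-10}$, then $\omega\rho>|k|$ and $\rho\le d$ at $y_-$. Hence $W$ and $W'$ are positive there, by (2.5).

Lemmas 8 and 9 now give $\|u\|\lesssim|c_+|+\|\mathfrak f\|_\infty$. By (4.5),
$$|c_+|^2\lesssim P^{-N_1}\|u\|^2+\|\mathfrak f\|_\infty\|u\| .$$
The implicit exponents do not depend on $N_1$. Fix $N_1$ large enough to absorb the first term.

*Tame, not near threshold.* Both fluxes have modulus $\approx1$. Thus (4.5) bounds either amplitude in terms of the other, and Lemma 9 gives (4.4). If $k>0$ the fluxes have opposite signs, and (4.5) bounds both amplitudes.

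*Not tame.* Here $k>1$ and $q>0$. The fluxes have opposite signs, and by (2.8) at least one has modulus $\approx1$. So (4.5) bounds one amplitude, which suffices by Lemma 9. ∎

## 5. Low frequencies and superradiance

### 5.1 Low frequencies

Suppose $\omega\le P^{-N_3}$. We prove (4.3) by an Agmon-type argument across the long centrifugal barrier.

Let $J=[y_1,y_2]\subset I$ be the region $C_2P\le r\le1/(C_2\omega)$, with $C_2$ a large constant. Then $|J|\ge(N_3-C)\log P$. By (2.2) and (4.1), the real part of the potential in (2.4) is at most $-\gamma_0^2$ on $J$, where
$$\gamma_0=\sigma+\tfrac14\ge\gamma+\tfrac14 .$$

Let $\vartheta$ equal $0$ to the left of $J$, $y-y_1$ on $J$, and $|J|$ to its right. Then $(z+h_0)^{-1}\approx e^\vartheta$. Normalise so that $|\mathfrak f|\le e^{-\gamma\vartheta}$, and put
$$A_1=\sup_{y\le y_1}|U|,\qquad A_2=e^{\gamma|J|}\sup_{y\ge y_2}|U| .$$
On $J$ we have $|u|''\ge\gamma_0^2|u|-|\mathfrak f|$. Comparison gives
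$$|u(y)|\le A_1e^{-\gamma_0(y-y_1)}+A_2e^{-\gamma|J|}e^{-\gamma_0(y_2-y)}+Ce^{-\gamma(y-y_1)}.\tag{5.1}$$
The same bound holds for $u'$ up to a factor $P^C$.

Let $\Lambda=N_2\log P$. Multiply $u$ by a cutoff that passes from $1$ to $0$ on $[y_1+\Lambda,y_1+\Lambda+1]$. The result is admissible with $c_+=0$. Likewise, a cutoff that passes from $0$ to $1$ on $[y_2-\Lambda-1,y_2-\Lambda]$ gives an admissible function with $c_-=0$.

Apply (4.4) to both, and estimate the commutators by (5.1):
$$A_1+A_2\lesssim e^{\gamma\Lambda}+(A_1+A_2)\big(e^{-\gamma_0\Lambda}+e^{\gamma_0\Lambda-|J|/4}\big).$$
The implicit exponent is independent of $N_2$ and $N_3$. Fix $N_2$, and then $N_3$, large enough to absorb the last term. Together with (5.1), this proves (4.3).

### 5.2 A uniform Whiting estimate

Now let $\omega>P^{-N_3}$. Then $z+h_0\approx1$, so it suffices to take $\gamma=0$. By Lemma 10, only the case $k<0$, not near threshold, remains. It is tame, and $\omega\approx1$ and $|F(u_H)|\approx1$.

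**Lemma 11.** In this case $\mathcal W=\operatorname{Wr}(u_H,u_\infty)$ satisfies $|\mathcal W|\gtrsim1$.

The transform below is Whiting's [W], developed on the real axis in [S, AMPW, T]. See [PV] for its interpretation as the Fourier transform of a dual solution. Its flux at infinity can be exponentially small as $d\to0$, so we use only the sign of that flux. The quantitative information comes from the interval between the two finite singular points.

*Proof.* Write $u_H=A\,\overline{u^\infty_{-s}}+B\,u_s^\infty$, so that $|\mathcal W|\approx|A|$. By Lemma 7 for both spins,
$$1\lesssim|F(u_H)|^{1/2}\lesssim|U_H(y_+)|\lesssim|A|+|B| .$$
It therefore suffices to prove $|B|\lesssim|A|$.

*Step 1: the transform.* The function $g=\Delta^{-\frac14-\frac s2}e^{-i\Theta}u_H$ solves
$$\Delta g_{xx}+\big[2(1+s)x+2iK\big]g_x+\big[2(2s+1)i\omega r-Q+s+s^2\big]g=0 .$$
Near the horizon it is $\rho^{-s-ik/d}$ times an analytic function. The exponent is not real, so the distributions $\rho_+^{-s-ik/d+n}$ are defined by analytic continuation. They obey the usual rules for differentiation and for multiplication by $\rho$. Hence $g$ extends to a tempered distribution, supported in $x\ge d$, that solves the equation on all of $\mathbb R$.

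Put $\nu=4\omega$. As $x\to\infty$,
$$g=A\,e^{i\theta_0}e^{-2i\omega x}x^{-1-i\nu}(1+\cdots)+B\,x^{-1-2s}(1+\cdots),\tag{5.2}$$
where $\theta_0$ is real and the brackets are smooth functions of $1/x$.

The transform $G(\xi)=\int e^{i\xi x}g\,dx$ is holomorphic for $\operatorname{Im}\xi>0$. Put $p=\xi(\xi-2\omega)$ and $K_0=k-2\omega d<0$. Since $K=\omega\Delta+2\omega x+K_0$, the transformed equation is
$$pG_{\xi\xi}+\big[(1-2s)(\xi-2\omega)+(1-i\nu)\xi\big]G_\xi+\big[d^2p+2K_0\xi-Q+s^2-s+(s-\tfrac12)i\nu\big]G=0.\tag{5.3}$$
On $(0,2\omega)$ and on $(2\omega,\infty)$, the function $V=\xi^{\frac12-s}|\xi-2\omega|^{\frac{1-i\nu}2}G$ solves $V_{\xi\xi}+\mathcal UV=0$, with the real potential
$$\mathcal U=d^2+\frac{2K_0\xi-Q+s^2-\frac12}p+\frac{\frac14-s^2}{\xi^2}+\frac{1+\nu^2}{4(\xi-2\omega)^2}.\tag{5.4}$$

Below, $\epsilon=P^{-C}$ is a sufficiently small radius.

*Step 2: the point $2\omega$.* The exponents of (5.3) there are $0$ and $i\nu$. Thus
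$$G=a_1G_1+a_2(\xi-2\omega)^{i\nu}G_2,\qquad 0\le\arg(\xi-2\omega)\le\pi,$$
with $G_j$ holomorphic and $G_j(2\omega)=1$. The Frobenius recursions divide by $n(n\mp i\nu)$, whose modulus is at least $n^2$. So $G_j$ and $\partial_\xi G_j$ are $\lesssim1$ for $|\xi-2\omega|\le\epsilon$.

The integral $\int_1^\infty e^{i\xi x}x^{-1-i\nu}dx$ equals $\Gamma(-i\nu)(-i\xi)^{i\nu}$ plus an entire function. Apart from the leading $A$-term, everything in (5.2) contributes a function continuous at $2\omega$. Therefore
$$|a_2|^2=|A|^2\,|\Gamma(-i\nu)|^2e^{\pi\nu}=\frac{2\pi|A|^2}{\nu(1-e^{-2\pi\nu})}\lesssim|A|^2 .$$

As $\xi\to+\infty$, the behaviour of $G$ is determined by the singularity of $g$ at $x=d$. It is $e^{id\xi}$ times a symbol of order $s-1$. So $V$ is $e^{id\xi}$ times a symbol of order zero, and the constant $\operatorname{Im}(\bar VV_\xi)$ on $(2\omega,\infty)$ is nonnegative. As $\xi\downarrow2\omega$, this constant is
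$$\tfrac\nu2(2\omega)^{1-2s}\big(|a_2|^2-|a_1|^2\big).$$
Hence $|a_1|\le|a_2|$.

In the closed upper half-plane, $|(\xi-2\omega)^{i\nu}|\le1$. We conclude that $|G|+|G_\xi|\lesssim|A|$ at $\xi=2\omega-\epsilon$.

*Step 3: the interval $[\epsilon,2\omega-\epsilon]$.* Let $\mu=\xi^{-1}+(2\omega-\xi)^{-1}$. Here $p<0$, $K_0<0$ and $Q\ge-C$. So (5.4) gives $\mathcal U\ge-C\mu^2$.

Put $\mathcal U_1=\mathcal U+(C+1)\mu^2$ and $E=|V_\xi|^2+\mathcal U_1|V|^2$. Then
$$|E_\xi|\le\big(|\partial_\xi\log\mathcal U_1|+(C+1)\mu\big)E .$$
The function $\mathcal U_1$ is $\approx1$. It is rational of bounded degree, so it has a bounded number of intervals of monotonicity. The coefficient of $E$ therefore has integral $O(\log P)$. Hence $|G|+|G_\xi|\lesssim|A|$ at $\xi=\epsilon$.

*Step 4: the point $0$.* The exponents of (5.3) there are $0$ and $2s$. So
$$G=\xi^{\min(0,2s)}G_3+\xi^{\max(0,2s)}G_4\log\xi,$$
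with $G_3,G_4$ holomorphic in $|\xi|<2\omega$. The $A$-part of (5.2) has a transform smooth at $0$. Transforming the $B$-part shows that $B$ is a fixed nonzero multiple of $G_4(0)$ if $s\ge0$, and of $G_3(0)$ if $s<0$.

On $|\xi|=\epsilon$, equation (5.3) reads $(\xi\partial_\xi)^2G=O(1)\,\xi\partial_\xi G+O(1)\,G$. So $G$ remains $\lesssim|A|$ when continued twice around this circle. The difference of two branches bounds $G_4$ on the circle, and then $G_3$ is bounded there too. The maximum modulus principle gives $|B|\lesssim|A|$. ∎

We can now finish (4.3). The vector $U_\infty(y_-)$ differs from a multiple of $U_H(y_-)$ by a vector of size $\lesssim|\mathcal W|$. Subtract from $u_\infty$ a function supported in $[y_-,y_-+\frac12]$, of $C^2$ norm $\lesssim|\mathcal W|$, with that vector as Cauchy data. The result is admissible with $c_+=1$. So (4.4) gives $\|u_\infty\|\lesssim1+|\mathcal W|$.

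For admissible $u$, integrating $\operatorname{Wr}(u,u_\infty)'=-\mathfrak fu_\infty$ gives
$$c_-\mathcal W=\int_I\mathfrak f\,u_\infty\,dy.\tag{5.5}$$
Lemma 11 yields $|c_-|\lesssim\|\mathfrak f\|_\infty$. Now (4.4) proves (4.3).

### 5.3 Proof of Proposition 5

By Lemma 7, a smooth homogeneous solution is admissible. It vanishes by (4.3), which gives uniqueness.

Given $f$, take the particular solutions of Lemma 7 at both ends. Cut them off between $t_0$ and $2t_0$ and subtract them. This leaves a source supported in $I$. The admissible two-point problem on $I$ has trivial kernel, so it is solvable. Extend its solution by $c_-u_H$ and $c_+u_\infty$.

On each end zone, $w_\gamma$ is comparable to a constant and $\varkappa\partial_z$ is comparable to $\pm\partial_t$. So Lemma 7 and (4.3) give the estimate there. On $I$, higher derivatives are bounded by differentiating (2.4). ∎

## 6. Proof of Theorem 1

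Assume first that $a<1$. Let $\chi(\tau)$ be a smooth cutoff passing from $0$ to $1$ inside $(0,1)$. Let $f=f_m(\omega)$ be the time Fourier transform of the $m$-th azimuthal mode of $\mathcal L(\chi\Psi)$.

Put $L=\log(3/h_*)$ and $\langle\omega,m\rangle=1+|\omega|+|m|$. In this section, $A\preceq B$ means that for every $\mu$ there are $C$ and $N$, independent of $a$, such that
$$A\le C\,\mathbb D_N\langle\omega,m\rangle^{-\mu}L^NB .$$
By the finite-time estimates, all derivatives of $f$, including those in $\omega$, are $\preceq1$. No factor of $L$ is needed for this.

Extend $\|\cdot\|_{n,\gamma}$ to functions of the angles by replacing the absolute value with the $H^n(S^2)$ norm. Powers of $\mathcal Q$ and Sobolev norms control one another up to powers of $\langle\omega,m\rangle$. So we may sum Proposition 5 over $\ell$, using (2.2). The resolvent $\mathcal R=\mathcal L(\omega)^{-1}$ then satisfies
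$$\|\mathcal Rf\|_{n,\gamma}\le C\big(\langle\omega,m\rangle L\big)^N\|f\|_{N,\gamma}\qquad(\omega k\neq0,\ \gamma=0,\dots,\beta).\tag{6.1}$$

### 6.1 Removing a Taylor polynomial

For $s\neq0$ the weight has a negative power at one end. We first remove the leading Taylor terms of $f$ there.

If $s>0$, work at the horizon with $\mathcal P$, the unknown $\phi$ and $t=\rho$. If $s<0$, work at infinity with $\mathcal L$ and $t=z$. By (1.1) and (2.3), the operator acts by
$$t^n\mapsto\kappa_nt^{n-1}+B_nt^n+e_nt^{n+1}+\cdots,$$
where $e_n$ is a polynomial in $\omega$ and $m$, and
$$\begin{array}{lll}s>0:&\kappa_n=2n\big((n-s)d-ik\big),&B_n=(n-\sigma)(n-\sigma+1)-\mathcal Q+2i\omega r_+(2s-1-2n),\\[2pt] s<0:&\kappa_n=-2in\omega,&B_n=(n-\sigma)(n-\sigma+1)-\mathcal Q+16\omega^2-4am\omega-4is\omega .\end{array}$$

For $0\le n<\sigma$ and all real $\omega$, the inverse $B_n^{-1}$ exists on $L^2$, with norm $O(1+|m|)$. If $|\omega|(1+|m|)$ is small, this follows from $L_s\ge\sigma(\sigma+1)$. Otherwise it follows from the imaginary part. Consequently $B_n^{-1}$ and its $\omega$-derivatives are polynomially bounded on Sobolev spaces.

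Let $f_0+f_1t+\cdots$ be the source in these variables. For $\sigma=1$, use the approximate solution $B_0^{-1}f_0$. Its error is divisible by $t$. For $\sigma=2$, use $b_0+b_1t$, where
$$b_1=B_1^{-1}(f_1-e_0B_0^{-1}f_0),\qquad b_0=B_0^{-1}(f_0-\kappa_1b_1).$$
Its error is a smooth multiple of $\kappa_1t$ plus a smooth multiple of $t^2$.

Convert this approximate solution to the variable $\Psi$, multiply by a fixed cutoff near the relevant end, and call the result $\Psi^0$. For $s=0$ put $\Psi^0=0$. Then $\Psi^0$ is smooth in $\omega$ and obeys the same bounds as $f$. Its inverse Fourier transform decays faster than any power of $\tau$.

By the form of the error, $f^1=f-\mathcal L\Psi^0$ satisfies
$$\|\partial_\omega^jf^1\|_{n,\beta}\preceq\begin{cases}h^{-j},&s\ge0,\\ h_0^{-j},&s<0.\end{cases}\tag{6.2}$$

### 6.2 Regularity in $\omega$

Let $\Psi^1=\mathcal Rf^1$. The operators $\partial_\omega\mathcal L$ and $\partial_\omega^2\mathcal L$ are of order at most one in $z$, and higher $\omega$-derivatives vanish. From the definition of the norms,
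$$\|\partial_z\Psi\|_{n,\gamma-1}\le Ch^{-1}\|\Psi\|_{n+1,\gamma},\qquad\|\partial_z\Psi\|_{n,\gamma}\le Ch_*^{-1}\|\Psi\|_{n+1,\gamma}.$$
Expand $\partial_\omega^j\Psi^1$ using $\partial_\omega\mathcal R=-\mathcal R(\partial_\omega\mathcal L)\mathcal R$. Start at $\gamma=\beta$. Use the first inequality until $\gamma=0$, and the second afterwards. With (6.1) and (6.2), this gives
$$\|\partial_\omega^j\Psi^1\|_{n,0}\preceq h^{-\min(j,\beta)}\,h_*^{-(j-\beta)_+}.\tag{6.3}$$

We must also rule out jumps at the excluded points $\omega_*\in\{0,m\Omega\}$. For fixed $d>0$, the norms at $\omega_*+\epsilon$ and $\omega_*-\epsilon$ are uniformly equivalent as $\epsilon\to0$. Apply the resolvent identity between these two frequencies to each factor of the expansion.

At fixed $z>0$, the two values of $\partial_\omega^j\Psi^1$ then differ by $O(\epsilon|\log\epsilon|^N)$, provided that $\omega_*\ne0$ or $j<\beta$. In the latter case the extra factor is estimated by lowering $\gamma$ once more. By (6.3), these derivatives are therefore absolutely continuous across $\omega_*$.

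### 6.3 The Fourier representation

For $z>0$ define
$$\widetilde\Psi=\sum_m\frac1{2\pi}\int e^{-i\omega\tau}(\Psi^0+\Psi^1)\,d\omega .$$
Since $h\ge d>0$, this is smooth for $z>0$. It solves $\mathcal L\widetilde\Psi=\mathcal L(\chi\Psi)$ and tends to zero as $\tau\to-\infty$. We claim that $\widetilde\Psi=\chi\Psi$.

For fixed $d$, the unweighted $C^n$ norm of $\Psi^1$ grows at most like a power of $1/|\omega|$ as $\omega\to0$. So for large $j$, the function $T^j\widetilde\Psi$ is as regular as we wish up to $z=0$. By the Riemann–Lebesgue lemma, its $\mathbb D_J$ norm on $\{\tau=\tau_0\}$ tends to zero as $\tau_0\to-\infty$.

This function solves the homogeneous equation for $\tau<0$. Apply (SB), extended by density, starting from time $\tau_0$, and let $\tau_0\to-\infty$. We get $T^j\widetilde\Psi=0$ for $\tau<0$. By uniqueness, $T^j\widetilde\Psi=T^j(\chi\Psi)$ everywhere.

So $\widetilde\Psi-\chi\Psi$ is a polynomial in $\tau$ that tends to zero at $-\infty$. This proves the claim.

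### 6.4 Fourier inversion

Let $r\le R$, and let $p\le\beta$ be the exponent in (1.2). Let $Y(\omega)$ be the contribution of $\Psi^1$ to the Fourier transform of the quantity estimated there. Both $d$ and $|\omega-m\Omega|$ are at most $C\langle\omega,m\rangle h$. So (6.3) and Sobolev embedding give
$$|\partial_\omega^{n}Y|\preceq(\zeta+h)^p\,h^{-\min(n,\beta)}\,h_*^{-(n-\beta)_+}\qquad(0\le n\le\beta+1).$$

We may assume $\tau\ge200$. With $\delta Y(\omega)=Y(\omega+\pi/\tau)-Y(\omega)$, we have
$$\int e^{-i\omega\tau}Y\,d\omega=(-2)^{-\beta-1}\int e^{-i\omega\tau}\delta^{\beta+1}Y\,d\omega .$$
Note that $(\zeta+h)^p(h\tau)^{-\beta}\le(\zeta+\tau^{-1})^p$ whenever $h\tau\ge1$. Split the last integral into three regions.

1. *The region $h_*\ge100/\tau$.* Using $\beta+1$ derivatives,
$$|\delta^{\beta+1}Y|\preceq\tau^{-1}h_*^{-1}(\zeta+\tau^{-1})^p .$$
Integrating $h_*^{-1}L^N$ against the rapidly decaying factor costs a power of $\log\tau$.

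2. *The region $h_0<100/\tau\le h$.* This has measure $O(1/\tau)$. Using $\beta$ derivatives, as §6.2 permits, bounds the integrand by $(\zeta+\tau^{-1})^p$ times local averages of translates of $L^N$.

3. *The region $h<100/\tau$.* Here we estimate the translates of $Y$ directly. If $p\ge-\frac12$ or $\zeta\ge1/\tau$, then
$$\int_{h\le C/\tau,\ |k|\le C/\tau}(\zeta+h)^pL^N\,d\omega\le C\tau^{-1}(\log\tau)^N(\zeta+\tau^{-1})^p .$$

Summing over $m$ proves (1.2) whenever $p\ge-\frac12$ or $\zeta\ge1/\tau$.

For $p\le-\frac32$ and $\zeta<1/\tau$, use downward induction on $p$. One more $T_H$ derivative gives a quantity with exponent $p+1<0$. Integrate its bound along the flow of $T_H$ from time $3$. Since
$$\int_3^\tau t^{-p-2}(\log t)^Ndt\le C\tau^{-p-1}(\log\tau)^N,$$
we obtain (1.2).

For $r\ge R$, let $p\le0$ be the exponent in (1.3). Then $|\partial_\omega^nY|\preceq(z+h_0)^ph_*^{-n}$. Repeat the argument with $\beta$ replaced by $0$, with $h$ and $h_0$ exchanged, and with $z,T$ in place of $\zeta,T_H$. This proves (1.3) for $z>0$, and by continuity at $z=0$.

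### 6.5 The extremal limit

Given data for $a=1$ on $[0,1]\times S^2$, restrict them to $[0,z_+(a)]\times S^2$ and solve with $a<1$. As $a\to1$, these solutions converge with all derivatives, on bounded time intervals, to the extremal solution. The constants in (1.2) and (1.3) do not depend on $a$, so the estimates pass to the limit. ∎

## 7. Energies and Maxwell fields

We assign an *order* to monomials as follows:

- for $r\le R$, the monomial $\zeta^ed^{\,l}T_H^j\partial_z^i\Gamma^\alpha\Psi$ has order $s+e+l+j-i$;
- for $r\ge R$, the monomial $z^eT^j\partial_z^i\Gamma^\alpha\Psi$ has order $-s+e+j-i$.

By Theorem 1, a combination of monomials of nonnegative order, with bounded coefficients, is bounded by
$$C\lambda\,(\zeta+\tau^{-1})^{-1/2},\qquad\text{respectively}\qquad C\lambda\,(z+\tau^{-1})^{-1/2}.\tag{7.1}$$
Its squared $L^2(dz\,dS^2)$ norm is thus $O(\lambda^2)$, after increasing $N$. Since $D\le C(\zeta+d)^2$, this proves Corollary 2.

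**Proof of Theorem 3.** We use the notation of [BT], writing $\nabla$ for its horizontal connection and $\Sigma=r^2+a^2\cos^2\theta$. By [BT, Lemma 3.2], $r^3\alpha$ and $r\underline\alpha$ equal the variables $\Psi$ of spin $+1$ and $-1$, up to smooth nonvanishing factors. So the bounds for $\alpha$ and $\underline\alpha$ are cases of (1.2).

*The conjectured estimates.* In our coordinates the principal null vectors of [BT] are
$$e_3=z^2\partial_z+(2+4z)T,\qquad\Sigma e_4=4r_+T_H+4a^2\zeta T-D\partial_z .$$
We use their quantities
$$\mathfrak T(\alpha)=\tfrac12\Sigma(\nabla_3\alpha+\underline\chi\cdot\alpha),\qquad\underline{\mathfrak T}(\underline\alpha)=\tfrac12\Sigma(\nabla_4\underline\alpha+\chi\cdot\underline\alpha+\hat\omega\underline\alpha).$$

For $r\le R$, $\alpha$ has order $1$ and $\underline\alpha$ has order $-1$. The operator $\nabla_3$ lowers the order by at most one, and horizontal derivatives do not lower it. Each of $\nabla_4$, $\chi$, $\hat\omega$, $r-1$ and the weight $\sqrt\Delta$ raises it by at least one. So $\mathfrak T(\alpha)$ and $\underline{\mathfrak T}(\underline\alpha)$ have order at least $0$.

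For $r\ge R$, $r^2\alpha$ is $z$ times a quantity of order $-1$, and $r\underline\alpha$ has order $1$. The operator $\nabla_3$ raises the order by one and preserves divisibility by $z$. The operator $r\nabla$ does not lower the order, and $r^2\nabla_4$ lowers it by at most one. So
$$r\,\underline{\mathfrak T}(\underline\alpha)=\tfrac12\Sigma\big(\nabla_4+O(z^2)\big)(r\underline\alpha)$$
has order at least $0$. We read the expression $\underline{\mathfrak T}(r\underline\alpha)$ in the energies of [BT] as this quantity, as its identification with $\Phi^{[-1]}$ in [BT, §4.1.1] requires.

The degenerate energies $\mathbb E^1[r^2\alpha]$ and $\mathbb E^1[r\underline\alpha]$ of [BT, §4.1] use the measure $dr=z^{-2}|dz|$. By the rules above, each weighted term in them, divided by $z$, has nonnegative order. The commutators $(1-1/r)\nabla_3$, $\nabla_4$ and $\nabla$ preserve this property. Hence, for every $J$,
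$$\mathbb E^J[r^2\alpha](\tau)+\mathbb E^J[r\underline\alpha](\tau)\le C\lambda(\tau)^2 .$$

On the horizon, $\alpha$ and its tangential derivatives are $O(\tau^{-1/2}\lambda)$. So $\mathbb E_{\mathcal H^+}[r^2\alpha](\tau,\infty)\le C\lambda(\tau)^2$. By (7.1), the squares of $\mathfrak T$, $\underline{\mathfrak T}$ and their horizontal derivatives are $O(\tau\lambda^2)$ there.

Together with the finite-time estimates, these bounds imply every estimate in the conjecture. The time function of [BT] differs from $\tau$ by a bounded smooth function of $z$, which affects only the constants.

*The middle components.* By [BT, Proposition 3.3], for $r\le R$,
$$|\nabla\upsilon|\le C\big(|\mathfrak T(\alpha)|+|\underline{\mathfrak T}(\underline\alpha)|\big),\qquad|e_4\upsilon|\le C(|\nabla\alpha|+|\alpha|),\qquad|e_3\upsilon|\le C|\nabla\underline\alpha| .$$
Fix a sphere of constant $(\tau,r)$ and put $\mathcal E=\lambda(\zeta+\tau^{-1})^{-1/2}$. A unit tangent vector to it is a bounded combination of horizontal vectors, $e_4$ and $\Delta e_3$. So by (7.1), $\upsilon$ differs on the sphere from a constant $\upsilon_1$ by $O(\mathcal E)$.

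Subtract the Coulomb solution with value $\upsilon_1$. The pullbacks to the sphere of the remaining field and of its dual involve only $\upsilon-\upsilon_1$, $\alpha$ and $\Delta\underline\alpha$. Their integrals are therefore $O(\mathcal E)$.

By conservation of charge, these integrals are the charges of the Coulomb solution with value $\upsilon_0-\upsilon_1$. Evaluating those charges as $r\to\infty$ shows that they are the components of $4\pi(\upsilon_0-\upsilon_1)$, up to sign. Hence $|\upsilon-\upsilon_0|\le C\mathcal E$. ∎

## 8. Proof of Theorem 4

Take $m=\ell=5$. At $a=1$ and $\omega=m\Omega=5/2$, testing $\mathcal Q$ on the lowest spin-weighted spherical harmonic gives
$$Q+\tfrac14\le\tfrac{m^2}4+3m+\tfrac14<m^2=4\omega^2 .$$
The inequality $Q+\frac14<4\omega^2$ persists for nearby $(a,\omega)$. If also $k\ge2\omega d$, then $W\ge(k+2\omega\rho)/x\ge2\omega$. So $q>0$ everywhere, and Lemma 9 gives $|\mathcal W|\le P^C$.

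Let $S$ be the angular eigenfunction at $(a,\omega)=(1,5/2)$. Let $\Psi_a$ be the forward solution with source $f(\tau,z)S$, where $f$ is smooth and supported in $0<\tau<1$ and near $z=1/5$. It solves the homogeneous equation for $\tau\ge1$, and $\Psi^0=0$ in §6.1.

On the support of $f$, the solution $u_\infty$ depends continuously on $(a,\omega)$, up to $a=1$. Choose $f$ so that the integral in (5.5), written in the variable $r$, is nonzero at $(1,5/2)$.

The horizon value of the corresponding mode of $\phi$ is $c_-h^{s-1/2}/X$. So (5.5) bounds the Fourier transform of $\Psi_a|_{z_+}$ from below, while (6.3) bounds it and its derivatives from above.

By Theorem 1, the horizon traces converge as tempered distributions when $a\to1$. By (6.3), their transforms converge locally uniformly for $\omega>5/2$. Let $Y(\kappa)$ be the transform of the extremal trace at $\omega=5/2+\kappa$. For small $\kappa>0$ we obtain, in $L^2(S^2)$,
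$$\kappa^{s-\frac12}|\log\kappa|^{-C}\le\|Y(\kappa)\|\le\kappa^{s-\frac12}|\log\kappa|^C,\qquad\|Y'(\kappa)\|\le\kappa^{s-\frac32}|\log\kappa|^C.\tag{8.1}$$

Suppose that the trace were $O(\tau^{-\frac12-s-\epsilon})$ for some $0<\epsilon<\frac12$.

If $s>0$, then $Y$ is Hölder of order $s-\frac12+\epsilon$. The upper bound in (8.1) forces its Taylor polynomial of degree $s-1$ at $0$ to vanish. So $\|Y\|=O(\kappa^{s-\frac12+\epsilon})$, which contradicts the lower bound.

If $s\le0$, mollify $Y$ at scale $\delta=\kappa^{1+\epsilon/5}$. The assumed bound in time shows that the mollified value is
$$O(\delta^{s-\frac12+\epsilon})=O(\kappa^{s-\frac12+\epsilon/2}).$$
By (8.1), it differs from $Y(\kappa)$ by $O(\kappa^{s-\frac12+\epsilon/5}|\log\kappa|^C)$. This again contradicts the lower bound.

Translating time by $1$ gives the required solution. ∎
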